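\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\go}{\gamma^{\circ}}
\newcommand{\gt}{\tilde\gamma}
\newcommand{\step}[1]{\medskip\noindent\emph{#1.}}

\begin{document}
\title{Finite-size corrections for Sherrington--Kirkpatrick ground states:\\ The exponent is at least $4/5$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textsc{Matters Arising} from S.~Boettcher, arXiv:2302.10848 (2023).

\medskip
\noindent\textbf{Ref.~\cite{B23} judges a deep reinforcement learning heuristic~\cite{Fan} against finite-size corrections fitted to ground-state data. For the Sherrington--Kirkpatrick spin glass (SK), that baseline decays as $N^{-2/3}$. Here, we replace the fitted baseline by a theorem. With Gaussian bonds, the ground-state energy density lies within $N^{-4/5}$ of its limit, up to logarithms, both on average and for typical single instances. Thus the exponent $2/3$ cannot hold asymptotically, and a heuristic that keeps following it at large $N$ is missing the ground states.}

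\medskip
The ensemble in question has the Hamiltonian $H(\sigma)=-N^{-1/2}\sum_{i<j}J_{ij}\sigma_i\sigma_j$, with $\sigma\in\{\pm1\}^N$ and independent standard normal bonds. The average of $e_0=\min_\sigma H(\sigma)/N$ tends to Parisi's value $e_\infty\approx-0.7632$. The test in Ref.~\cite{B23}, also taken up in the reply~\cite{Reply}, assumes
\begin{equation}
\langle e_0\rangle_N\sim e_\infty+\frac{A}{N^{\omega}}+\ldots\qquad(N\to\infty).\label{FSC}
\end{equation}
For SK, the value $\omega=2/3$ is supported by simulations~\cite{EO} and by a replica argument~\cite{ABMM}. A replica calculation restricted to longitudinal fluctuations suggests about $0.8$ for the free energy~\cite{PST}. The best rigorous ground-state bounds in the literature are those of Aronow and Lopatto~\cite{AL},
\[
cN^{-11/12}\le\langle e_0\rangle_N-e_\infty\le CN^{-2/3},
\]
which still allow $\omega=2/3$.

\begin{theorem}
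There is a constant $C$ such that, for all large $N$,
\[
0\le\langle e_0\rangle_N-e_\infty\le\big\langle|e_0-e_\infty|\big\rangle_N\le N^{-4/5}(\log N)^C .
\]
\end{theorem}

Our starting point is the method of Ref.~\cite{AL}. From it we take the optimization of the order parameter along Guerra's interpolation~\cite{Guerra}, the observable $Z$ below, its Brascamp--Lieb estimate, and the comparison of neighboring quantile blocks. These control slow fluctuations of the overlap. The new step controls the fast ones. We show that Guerra's bound survives, at logarithmic cost per downward jump, for order parameters that oscillate (Lemma~\ref{upper}). Large fast fluctuations would let such an order parameter exceed this bound (Lemma~\ref{lower}), so they cannot occur (Lemma~\ref{fluct}). The use of second derivatives to control terms of the wrong sign is in the spirit of Ref.~\cite{Mourrat}.

Throughout, $q\in[0,1]$ and $u=1-q$, and we fix the scales
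\[
K=N^{1/5},\qquad y=K^{-4/5},\qquad x_0=K^{-2/3},\qquad u_0=K^{-4/3},\qquad\beta=N^{10}.
\]
The symbol $O(\cdot)$ hides an absolute constant, and $\lesssim$ hides a fixed power of $\log N$. We maximize $\cH(\sigma)=(2N)^{-1/2}\sum_{i,j}g_{ij}\sigma_i\sigma_j$, with independent standard normal $g_{ij}$. In law, this is $-H$ plus an independent centered Gaussian of variance $1/2$. Put $P=-e_\infty$ and $F(t)=t^{-1}\log\E e^{t\max\cH}$, so that $F(0)=-N\langle e_0\rangle_N$.

\step{The Parisi solution}
By Ref.~\cite{AC17}, $P$ is the minimum over nondecreasing integrable $\gamma\ge0$ of
\[
\cP(\gamma)=\Phi(0,0)-\tfrac12\int_0^1q\gamma\,dq,\qquad
\partial_q\Phi+\tfrac12(\Phi_{xx}+\gamma\Phi_x^2)=0,\quad\Phi(1,x)=|x|.
\]
Let $\Phi$ now belong to the minimizer $\gamma_*$, and evaluate it along $dY=\gamma_*\Phi_x\,dq+dB$, $Y_0=0$. We use three facts from recent preprints. First~\cite{HBC,OAI}, $\gamma_*$ is smooth on $[0,1)$, $\gamma_*(0)=0$, and
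\begin{equation}
\E\Phi_x^2=q,\qquad\E\Phi_{xx}^2=1 .\label{marg}
\end{equation}
Second, the coercive inequality of Ref.~\cite{OAI} states that, for $0<q<1$,
\begin{equation}
\E\big[\Phi_{xxxx}^2-12\gamma_*\Phi_{xx}\Phi_{xxx}^2+6\gamma_*^2\Phi_{xx}^4\big]\ge10^{-3}\gamma_*^2\,\E\Phi_{xx}^4 .\label{coer}
\end{equation}
Third, $\gamma_*(q)\ge kq$ near zero for some $k>0$. This is the zero-temperature limit of a bound proved uniformly at low temperature in Ref.~\cite{AL}. We deduce that, for $u\ge N^{-4}$ and a smaller $k$,
\begin{equation}
\sup_x\Phi_{xx}\lesssim\frac1{\sqrt u},\qquad\frac q{\sqrt u}\lesssim\gamma_*\lesssim\frac q{\sqrt u},\qquad\gamma_*'\ge\frac k{\sqrt u}.\label{shape}
\end{equation}

Indeed, $\Phi_{xx}\ge\gamma_*(1-\Phi_x^2)$, which is the scalar case of Eq.~\eqref{MC} below. Hence $\sqrt{1-\Phi_x^2}$ has It\^o drift at most $-\gamma_*^2/2$ times itself. At time $1-u/2$, Eq.~\eqref{marg} then gives $u/2\le e^{-\gamma_*(q)^2u/4}$. Thus $\gamma_*\le2\sqrt{\ell/u}$ with $\ell=\log(2/u)$. The gradient estimate for the heat equation with bounded drift, applied to $|\Phi_x|\le1$, gives $\Phi_{xx}=O(\sqrt{\ell/u})$.

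Next, $\Lambda(q)=\E\Phi_{xx}$ obeys $\Lambda'=-\gamma_*$. Also $\Lambda(1-)=0$, since $\Phi_{xx}$ is bounded in $L^2$ and tends to zero on the almost sure event $Y_1\ne0$. So $\Lambda=O(\sqrt{u\ell})$, while Eq.~\eqref{marg} gives $\Lambda\ge1/\sup\Phi_{xx}\ge c\sqrt{u/\ell}$. For small $u$ and $u'=u/\ell^3$, it follows that $u\gamma_*(1-u')\ge\Lambda(q)-\Lambda(1-u')\ge\Lambda(q)/2$. This is the lower bound on $\gamma_*$. Finally, differentiating $\E\Phi_{xx}^2=1$ twice identifies the left side of Eq.~\eqref{coer} as $2\gamma_*'\E\Phi_{xx}^3$. Log-convexity of moments gives $\gamma_*'\ge c\gamma_*^2/\Lambda$. Together with $\gamma_*'(0)>0$, this proves Eq.~\eqref{shape}.

Our reference order parameter is
\[
\go(q)=\gamma_*\big((1-N^{-4})q\big)+\nu_0(q).
\]
Here $\nu_0$ is smooth and supported in $[0,O(y)]$, with $\nu_0(0)=2y$, $\int\nu_0=0$ and $|\nu_0'|\le k/4$. After decreasing $k$, we have $(\go)'\ge k/\sqrt{u+N^{-4}}$. Moreover, $\|\go-\gamma_*-\nu_0\|_1\lesssim N^{-2}$.

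\step{The interpolation}
Let $0\le s\le1$, and let $\gamma:[0,1)\to[y,\beta]$ be right-continuous and of bounded variation. The measure $d\gamma$ includes atoms $\gamma(0)-y$ at $0$ and $\beta-\gamma(1-)$ at $1$. For $x\in\mathbb R^N$, solve
\begin{gather*}
\partial_q\Psi+\tfrac s2\big[\Delta\Psi+\gamma(|\nabla\Psi|^2-Nq)\big]=0,\\
\Psi(1,x)=f(g,x):=\beta^{-1}\log\sum_\sigma e^{\beta[\sqrt{1-s}\,\cH(\sigma)+x\cdot\sigma]},
\end{gather*}
and set $G_s(\gamma)=y^{-1}\log\E e^{y\Psi(0,0)}$. Expectations now refer to the following law. The bonds $g$ are tilted by $e^{y\Psi(0,0)}$, the field obeys $dX=s\gamma\nabla\Psi\,dq+\sqrt s\,dB$ with $X_0=0$, and $\sigma$ is drawn from the Gibbs weights in $f(g,X_1)$.

Given the history $\mathcal F_q$ of $(g,X)$, let $\sigma$ have mean $m_q=\nabla\Psi(q,X_q)$, covariance $C_q$ and second-moment matrix $S_q$. Spin reversal gives $m_0=0$. With the Hilbert--Schmidt norm, define $M_q=\nabla^2\Psi(q,X_q)$ and
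\begin{gather*}
z_q=|m_q|^2-Nq,\qquad Z_q=z_q+2(\sigma-m_q)\cdot m_q=Nu-|\sigma-m_q|^2,\\
\cE_q=\|S_q\|^2-2Nq|m_q|^2+N^2q^2=z_q^2+2m_q^TC_qm_q+\|C_q\|^2 .
\end{gather*}
It\^o's formula gives $dm=\sqrt sM\,dB$ and shows that $M$ has drift $-s\gamma M^2$. Thus
\begin{equation}
M_q=\E\Big[\int_q^1\gamma\,d[m,m^T]+\beta C_1\,\Big|\,\mathcal F_q\Big],\qquad\big(\inf_{t\ge q}\gamma(t)\big)C_q\preceq M_q\preceq\beta C_q .\label{MC}
\end{equation}
Completing the square gives the control representation~\cite{AC15}
\begin{equation}
G_s(\gamma)=\sup\Big\{\E\Big[f\Big(g,s\!\int\!\gamma\alpha\,dq+\sqrt sB_1\Big)-\frac s2\int\!\gamma(|\alpha|^2+Nq)\,dq\Big]-\frac{\mathrm{KL}(g)}y\Big\}.\label{control}
\end{equation}
The supremum runs over adapted controls $\alpha$ and laws of $g$, whose relative entropy is $\mathrm{KL}(g)$. It is attained at $\alpha=m$ and the tilted law. In particular, $G_s$ is convex in $\gamma$, with first variation $\frac s2\int\delta\gamma\,\E z\,dq$.

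Guerra's identity holds without monotonicity of $\gamma$:
\begin{equation}
\partial_sG_s=\frac1{4N}\,\E\int\cE_q\,d\gamma(q).\label{guerra}
\end{equation}
To see this, let $\Delta_J$ be the Laplacian in the variables $\sqrt{1-s}\,g$. Gaussian integration by parts gives
\[
\partial_sG_s=\E\Big[\tfrac12\int(\Tr M+\gamma z)\,dq-\tfrac12\Delta_J\Psi(0,0)-\tfrac y{4N}\|S_0\|^2\Big].
\]
As in Eq.~\eqref{MC}, $2N\E\Delta_J\Psi(0,0)=\E[\int\gamma\,d\|S\|^2+\beta(N^2-\|S_1\|^2)]$. Inserting this and Eq.~\eqref{MC} yields $(4N)^{-1}\E[\beta\cE_1-y\cE_0-\int\gamma\,d\cE]$, which is Eq.~\eqref{guerra}.

\step{Oscillating order parameters}
A \emph{grid} is a family of intervals $I=[l,l']$ with disjoint interiors and with $1\le|I|/(\delta\sqrt{1-l})\le4$. We allow two types:
\[
\delta=K^{-1},\quad I\subset[x_0/2,\,1-u_0/2];\qquad\text{or}\qquad\delta=K^{-5/6},\quad I\subset[0,2x_0].
\]
Put $a=k\delta/4$ and $\theta_I=\go(l)\ge a$. By Eq.~\eqref{shape} and $\go\ge2y$,
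\begin{equation}
\sum_I\frac1{\theta_I}\lesssim K,\qquad\frac1{a\theta_I}\lesssim\psi(q):=\frac{K(1-q^2)^2}{(1-q^2+u_0)^{3/2}(q^2+x_0^2)^{1/2}}\quad\text{for }q\in I.\label{psi}
\end{equation}

Each interval carries a parameter $p$, consisting of an integer $n\ge0$, a point $p_0\in I$, and points $p_1\le\dots\le p_{2n+1}$ in $I$. Let $\epsilon_i=-1$ for $i=2,4,\dots,2n$ and $\epsilon_i=1$ otherwise. Define $\gt=\go+\sum_I\nu_I$, where $\nu_I$ vanishes off $I$ and
\[
\nu_I(q)=a\Big[\sum_{i=0}^{2n+1}\epsilon_i1_{q\ge p_i}-\frac{2(q-l)}{|I|}\Big]\ \text{ on }I,\qquad b_I=\frac1a\int\nu_I\,dq.
\]
Thus a ramp is replaced by one plain step and one step that switches on and off. The only negative parts of $d\gt$ are the atoms with $\epsilon_i=-1$, and $\gt\ge\theta_I$ from time $l$ on.

Fix $\kappa\ge1$ with $\kappa\lesssim1$, and a constant $c_1$; both are chosen below. Set $\kappa_I=\kappa$, except that $\kappa_I=0$ if $l=0$. Let $\pi_I$ be Lebesgue measure on the points, weighted by $s^{c_1\kappa n}$ and summed over $n$. Its total mass is at most one. Solve the equation for $\Psi$ backwards with $\gt$, and at each left endpoint integrate out the parameter:
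\[
\Psi(l-,x)=\theta_I^{-1}\log\int e^{\theta_I\varphi(p)}\,\pi_I(dp),\qquad\varphi(p)=\Psi^p(l,x)-\kappa_IsNab_I^2 .
\]
Call the resulting value $T_s$ in place of $G_s$. In the associated law, $p$ is revealed at time $l$, with density proportional to $e^{\theta_I\varphi}$. Differentiating this rule twice adds $\theta_I$ times a covariance. Since $\theta_I=\gt(l)$, Eqs.~\eqref{MC} and \eqref{guerra} keep their form, apart from the explicit $s$-dependence of the penalty and of $\pi_I$. In Eq.~\eqref{control} one also chooses the conditional law of each $p$. This costs the penalty plus $\theta_I^{-1}$ times the entropy relative to $\pi_I$.

\begin{lemma}\label{upper}
For every grid and $N^{-2}\le s\le1$, we have $T_s-NP\lesssim K$. In particular, the empty grid gives $G_s(\go)-NP\lesssim K$.
\end{lemma}

\begin{proof}
We begin at $s=1$, where the bonds are absent. Equation~\eqref{control}, written in martingale form as in Ref.~\cite{AMS}, gives
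\[
T_1\le\E\Big[\sigma\cdot B_1+\tfrac12\int\gt z\,dq-\sum_I\kappa_INab_I^2\Big]+1 .
\]
Put $X^*_q=\int_0^q\gamma_*m\,dt+B_q$, $m^*_i=\Phi_x(q,X^*_i)$, $v=m-m^*$ and $R=\frac12\E\int\gamma_*|v|^2dq$. It\^o's formula for $\sum_i\Phi(q,X_i^*)$ shows that
\begin{equation}
\E\Big[\sigma\cdot B_1+\tfrac12\int\gamma_*z\,dq\Big]\le NP-R.\label{regret}
\end{equation}
The drift of $v_i$ is $-\gamma_*\Phi_{xx}v_i$. Hence the total quadratic variation satisfies
\[
\E[v]_t=\E|v_t|^2+2\E\int_0^t\gamma_*\sum_i\Phi_{xx}v_i^2\,dq .
\]
Averaging over $t\in[1-u/2,1-u/4]$ and using Eq.~\eqref{shape} gives $\E|v_q|^2\le\E[v]_q\lesssim R/\sqrt u$.

By Girsanov's theorem, the law of $X^*$ up to time $q$ has entropy at most $\gamma_*(q)R$ relative to $N$ independent copies of $Y$. We apply Hoeffding's inequality and the entropy inequality to the sums $\sum_i(\Phi_x^2-q)$ and $u\sum_i(\Phi_{xx}^2-1)$, which are centered under the product law by Eq.~\eqref{marg}. Along $X^*$, both have second moment $\lesssim N(1+R/\sqrt u)$. Now use $\big||m|^2-|m^*|^2\big|\le2\sqrt N|v|$ and $[m]=[m^*]+2[m^*,v]+[v]$, with Cauchy--Schwarz for the middle term. We obtain
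\begin{align}
\E z_q^2&\lesssim N(1+R/\sqrt u),\label{slow}\\
\E\int_J\big|d[m]-N\,dq\big|&\lesssim\sqrt{N(|J|/u)(1+R/\sqrt u)}+R/\sqrt u,\label{fast}
\end{align}
for $u\ge u_0/2$ and any interval $J$ on which $u$ varies by a factor of at most two.

Let $\bar\nu=ab_I/|I|$ on each $I$ with $l>0$, and $\bar\nu=0$ elsewhere. Then $\int_I\sqrt u\,\bar\nu^2dq=O(ab_I^2)$. By Young's inequality and Eq.~\eqref{slow}, a suitable $\kappa\lesssim1$ gives
\[
\tfrac12\E\int\bar\nu z\,dq\le\E\sum_I\kappa_INab_I^2+\tfrac14(1+R).
\]
The remainder $\nu_0+\sum_I\nu_I-\bar\nu$ has a primitive $\Gamma$ with $\Gamma(1)=0$. It is predictable, because the contribution of each $I$ is supported in $I$ and known at its left endpoint. As $z_0=0$,
\[
\E\int\Gamma'z\,dq=-\E\int\Gamma\,(d[m]-N\,dq).
\]
The contribution of $\nu_0$ to $\Gamma$ is $O(y^2)$ on a length $O(y)$. A grid of the first type contributes $O(\sqrt u/K^2)$, and one of the second type contributes $O(K^{-5/3})$ on a length $2x_0$. In each case Eq.~\eqref{fast}, summed over dyadic $u$, gives a bound $\lesssim\sqrt{K(1+R)}+R/K$. The term $-R$ in Eq.~\eqref{regret} absorbs all dependence on $R$, so $T_1-NP\lesssim K$.

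For $s<1$, Eq.~\eqref{guerra} gives
\begin{equation}
\partial_sT_s\ge\sum_I\E\Big[\frac a{4N}\sum_i\epsilon_i\cE_{p_i}-\kappa_INab_I^2+\frac{c_1\kappa n}{s\theta_I}\Big].\label{dT}
\end{equation}
Fix $I$, condition on the history before $l$, and write $\theta=\theta_I$ and $\zeta=4\kappa_INb_I$. Let $\E_p$ also condition on $p$, and let $\partial_i=\partial/\partial p_i$. The first variation is
\[
\partial_i\varphi=-\epsilon_i\tfrac{sa}2(\E_pz_{p_i}-\zeta).
\]
Delaying a downward jump has two effects on $\E_pz_{p_i}$. It prolongs the diffusion with the extra drift $sam$, which contributes at the rate $\E_p[s\|M\|^2-N+2sa\,m^TMm]$. It also adds $\frac{sa}2z$ per unit delay to the value function, and so changes the earlier drift. This contributes $\frac{sa}2\E_p\int_l^{p_i}\gt\,d[\hat z]$, where $\hat z_t=\E_p[z_{p_i}|\mathcal F_t]$. The latter term is at least $\frac{sa}2\theta\operatorname{Var}_pz_{p_i}$. Since $M\succeq\theta C$ and $\theta\ge a$, we find at each downward jump
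\begin{equation}
\partial_i^2\varphi+\theta(\partial_i\varphi)^2\ge\frac{s^2a^2\theta}4\,\E_p\big[(z-\zeta)^2+2m^TCm+\|C\|^2\big]-O(\kappa sNa).\label{second}
\end{equation}

We now integrate total derivatives against $\pi_I$: $\partial_i(e^{\theta\varphi}\partial_i\varphi)$ for downward jumps, and $\partial_i(h_ie^{\theta\varphi})$ for all jumps. Here $h_i=\zeta$, except that $h_1=\max(\zeta,0)$ and $h_{2n+1}=\min(\zeta,0)$ if $n\ge1$, and $h_1=0$ if $n=0$. Note that $|\partial_ih_i|\le4\kappa N$. There are two kinds of boundary terms.

On a face $p_i=p_{i+1}$, two jumps cancel and leave a configuration with $n-1$ in place of $n$. The normalized weight of this face is therefore at most the probability of $n-1$. The integrands satisfy $|h_i|=O(\kappa N)$ and $|\partial_i\varphi|=O(\kappa sNa)$, and there are $2n$ such faces.

At the endpoints of $I$, all boundary terms of $\partial_i(h_ie^{\theta\varphi})$ are nonpositive. For $p_1$ and $p_{2n+1}$ this follows from the choice of $h_i$. For $p_0$ it holds because $b_I\ge0$ when $p_0=l$, and $b_I\le0$ when $p_0=l'$.

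For upward jumps use $\cE\ge h_i^2+2h_i(z-\zeta)$. For downward jumps use Eq.~\eqref{second} and $z^2=(z-\zeta)^2+2\zeta(z-\zeta)+\zeta^2$. The integrations just described bound the cross terms and the left side of Eq.~\eqref{second}. Since $\sum_i\epsilon_ih_i^2=\zeta^2$, the result is
\[
a\,\E\sum_i\epsilon_i\cE_{p_i}\ge a\,\E\zeta^2-O\Big(\frac{\kappa N\,\E(n+1)}{s\theta}\Big).
\]
Now $a\zeta^2/4N\ge\kappa_INab_I^2$. For large $c_1$, Eq.~\eqref{dT} therefore gives $\partial_sT_s\ge-O(\kappa/s)\sum_I\theta_I^{-1}$. Integrate and use Eq.~\eqref{psi}.
\end{proof}

In the opposite direction, the oscillations may be placed with hindsight, at the price of the information used.

\begin{lemma}\label{lower}
Let $(g,X,\sigma)$ have the law belonging to $G_s(\gamma)$, with $s\ge N^{-2}$. For each $I$ in a grid, fix $n_I\le N^7$. Let its parameter $p$ be a function of $(g,X,\sigma)$ with at most $2^{n_I}$ values, all having $n=n_I$ and $\kappa_Ib_I=0$. Then
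\[
G_s(\gamma)+\frac s2\,\E\int(\gt-\gamma)Z\,dq-T_s\lesssim K+\sum_I\frac{n_I}{\theta_I}.
\]
\end{lemma}

\begin{proof}
Reveal each $p$ at the left endpoint of its interval. In the enlarged filtration, $dB=d\tilde B+\xi\,dq$ with $\tilde B$ a Brownian motion. Between revelations, $\frac12\E\int|\xi|^2dq$ equals the decrease in the conditional entropy of the revealed variables given $\mathcal F_q$~\cite{AIS}. Hence $\frac12\E\int_0^q|\xi|^2dt\le\sum_{I:\,l\le q}n_I$. Summation by parts gives $\E\int|\xi|^2/(2\gt)\,dq\le\sum_In_I/\theta_I$.

Smear each $p$ independently over its $N^{-20}$-neighborhood in the parameter domain. This has a negligible effect on the integrals and penalties, and makes the entropy relative to $\pi_I$ at most $\lesssim n_I+1$. In the control representation of $T_s$, keep the law of $g$ and take $\alpha=m+\xi/(\sqrt s\,\gt)$. The terminal field is then $X_1+s\int(\gt-\gamma)m\,dq$. Evaluate the terminal energy at $\sigma$, which loses at most $N/\beta$. The cross term in $|\alpha|^2$ has mean zero, because $\E\int m\cdot dB=\E\int m\cdot d\tilde B=0$. Subtracting Eq.~\eqref{control} for $G_s(\gamma)$ leaves the stated gain and costs.
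\end{proof}

\step{The minimizing order parameter}
Let $L$ be a sufficiently high power of $\log N$. The factors hidden in $\lesssim$ will not depend on $L$. Set
\[
s_0=L^5/K^2,\qquad\lambda(s)=L\max\{\log(s/s_0),0\},\qquad d\eta=\frac{dq}{L\sqrt{u+u_0}},
\]
and define the deficit
\begin{equation}
D(s)=NP+LK-\min_{\gamma:\,d\gamma\ge d\eta}\Big\{G_s(\gamma)-\lambda(s)\int\psi\,d\gamma\Big\}.\label{D}
\end{equation}
The constraint keeps the minimizer from having gaps, and the term with $\psi$ will pay the cost in Lemma~\ref{lower}. The function $\psi$ is decreasing, with $\psi(1)=\psi'(0)=\psi'(1)=0$, $\psi''=O(K^3)$ and $\psi'^2=O(K^3\psi)$. Since $d\eta\le O(1/L)\,d\go$, the reference $\go$ is admissible, and $D\ge0$ by Lemma~\ref{upper}.

\begin{lemma}\label{fluct}
Let $N^{-2}\le s<1$ and $D=D(s)\le N$. Every minimizer $\gamma$ in Eq.~\eqref{D} satisfies
\[
\frac sN\int\E\cE_q\,d\gamma\lesssim\Omega:=\frac DL+KL^2+1_{s>s_0}\int\psi\,d\gamma .
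\]
\end{lemma}

\begin{proof}
\emph{Optimality.} Let $V(q)=\frac s2\int_q^1\E z\,dt-\lambda\psi(q)+\text{const}$, normalized by $\min V=0$. The measure $d\gamma-d\eta$ is supported on $\{V=0\}$. Convexity and Lemma~\ref{upper} give $\int V\,d(\go-\gamma)\le D$. Therefore
\begin{equation}
\int V\,d\go\le2D,\qquad\int V\,d\gamma=O(D/L).\label{V}
\end{equation}
Write $Q(q)=\E|m_q|^2$, so that $Q'=s\E\|M\|^2$. We have $V''=\frac s2(N-Q')-\lambda\psi''\le sN$, $V'(0)=0$ and $V'(1)\ge0$. Following $V$ downhill to a zero of $V'$ shows that $V'^2\le2sNV$. Thus $\rho=\sqrt{V/(sN)}$ is $1/\sqrt2$-Lipschitz. From $\E z=-\frac2s(V'+\lambda\psi')$ we obtain
\begin{equation}
\frac sN\int(\E z)^2d\gamma=O(\Omega),\qquad Q(q)-Q(q-h)=O(N)\big(h+\rho(q)\big).\label{mean}
\end{equation}
Here and below, $m$, $Q$ and $Z$ are zero at negative times.

The atom of $\go$ at $1$ exceeds $\beta/2$, so Eq.~\eqref{V} gives $\rho(1)\le u_0$. Put $r=\rho(0)/4\le1/4$. Equation~\eqref{V} also gives $sNr^3=O(D)$. Let $\mu$ be $d\gamma$ with the part of $\eta$ on $[0,r]$ removed. Since $\E\|S_q\|^2$ is increasing, $\E\cE_q=O(\E\cE_t+N^2r^2)$ for $q\le r\le t\le2r$. It therefore suffices to prove the lemma with $\mu$ in place of $d\gamma$ on the left.

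With $h$ running over the powers of two in $[N^{-40},2]$, define
\[
\Xi(q)=1+\frac{Q'(q)}N+\sum_h\frac{Q(q)-Q(q-h)}{Nh}.
\]
Set $\Xi=0$ beyond $1$, let $\Xi_\varepsilon(q)$ be its average over $[q,q+\varepsilon]$, and let $\Xi_0=\Xi$. On any interval $J$ with $\min_J\rho=O(|J|)$, the average of $\Xi$ is $\lesssim1$. This follows from Eq.~\eqref{mean}, directly for $h>|J|$ and by telescoping otherwise. Consequently
\begin{equation}
\int\Xi_\varepsilon\,\frac{d\mu}\gamma\lesssim1\qquad(\varepsilon\ge0).\label{Xi}
\end{equation}
Indeed, for the part $d\gamma-d\eta$ we use $\rho=0$ and $\int d\gamma/\gamma\le\log(\beta/y)$. For the part $\eta$, divide $[r,1]$ into $O(\log N)$ intervals $J$ of length comparable to $\min(q+y,u+u_0)$. On each of them, $\rho=O(|J|)$ and $d\eta/\gamma=O(dq/|J|)$.

\emph{Approximate monotonicity.} For $q\le t$,
\begin{equation}
Z_t-Z_q+N(t-q)=|m_t-m_q|^2+\chi(q,t),\qquad\chi(q,t)=2(\sigma-m_t)\cdot(m_t-m_q).\label{mono}
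\end{equation}
The drift $-s\gamma M^2$ and Jensen's inequality give $\E[M_t|\mathcal F_{t-h}]\preceq(syh)^{-1}$, a bound of the kind familiar from stochastic localization~\cite{Eldan}. Split $m_t-m_q$ at the times $t-h$, for the dyadic $h$ above, and apply this bound to each piece. The last piece is negligible because $\|M\|\le\beta N$. With $C_t\preceq M_t/\gamma(t)$, we get
\begin{equation}
\E\chi(q,t)^2+\E\|C_t\|^2\lesssim\frac{N\,\Xi(t)}{sy\,\gamma(t)}.\label{noise}
\end{equation}
By Eq.~\eqref{Xi}, such terms contribute $\lesssim1/y\le K$ after integration against $(s/N)\,d\mu$. As $\E\cE\le\E Z^2+\E\|C\|^2$, it remains to bound $\int\E Z^2d\mu$.

\emph{Slow fluctuations.} By Girsanov's theorem, the law of $(g,X)$ given $\sigma$ is a Gaussian law multiplied by the exponential of a linear function and by $\exp[-\int\Psi(q,X_q)\,d\gamma]$. The function $\Psi$ is jointly convex in $(g,x)$, and the variation of $Z_q$ is $2(\sigma-m_q)\cdot\delta m_q$. The Brascamp--Lieb inequality~\cite{BL} and Cauchy--Schwarz for the Hessian of $\Psi$ give, for bounded deterministic $\phi$,
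\begin{equation}
\operatorname{Var}\int\phi Z\,d\gamma\le4\int\phi^2\,\E\Tr(MC)\,d\gamma .\label{BL}
\end{equation}
Averaging over $\sigma$ adds no variance, by gauge symmetry. This is the argument of Ref.~\cite{AL}.

Cut $\mu$ into consecutive blocks $\mu_j$ of equal mass $w\in[1,2]/(KL^2)$, splitting atoms if necessary. Let $\bar Z_j=w^{-1}\int Z\,d\mu_j$. Since $\Tr(MC)\le\|M\|^2/\gamma$, Eqs.~\eqref{mean}, \eqref{Xi} and \eqref{BL} give
\[
\frac{sw}N\sum_j\E\bar Z_j^2\lesssim\frac1w+\Omega\lesssim\Omega .
\]
Let $J_j$ be the interval spanned by blocks $j-1$, $j$ and $j+1$. At the two ends, use the points $0$ and $1$ as neighbors with $\bar Z=0$; this is allowed since $Z_0=0$ and $Z_q\le Nu$. Draw $x,x'$ independently from $\mu_j/w$ and put
\[
U_j=\min\big\{\E_{x'}|Z_x-Z_{x'}|,\ N|J_j|\big\}.
\]
Compare $Z_x$ with $\bar Z_j$, or through Eq.~\eqref{mono} with $\bar Z_{j\pm1}$. This gives
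\begin{equation}
\frac sN\int\E Z^2d\mu\lesssim\Omega+\frac{sw}N\sum_j\E U_j^2.\label{split}
\end{equation}

The interiors of the $J_j$ overlap at most threefold. Since $\mu\ge\eta$ on $[r,1]$, we have $|J_j\cap[r,1]|=O(Lw\sqrt{u+u_0})$. The bound $U_j\le N|J_j|$ now disposes of three cases in Eq.~\eqref{split}. If $r>Lw$, the $J_j$ that meet $[0,r]$ contribute $O(sNwr^2)=O(D/L)$. Those that meet $[1-u_0,1]$ contribute $O(NLw^2u_0^{3/2})=O(K)$. If $s\le s_0$, all others contribute $O(s_0NLw^2)=O(KL^2)$, and we are done.

\emph{Fast fluctuations.} Let $s>s_0$ and consider the remaining blocks, which have $|J_j|=O(\sqrt u/(KL))$. For dyadic $\varepsilon\in[N^{-7},|J_j|]$, define
\[
\Pi_{j,\varepsilon}(x,x')=\Big(\int_x^{x+\varepsilon}Z\,dq-\int_{x'-\varepsilon}^{x'}Z\,dq\Big)_+ .
\]
We claim that, for each $\varepsilon$,
\begin{equation}
sw\sum_{j:\,|J_j|\ge\varepsilon}\E\Pi_{j,\varepsilon}\lesssim\Omega .\label{pulse}
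\end{equation}
The blocks in this sum fall into $O(1)$ classes with two properties. Within a class, the $\varepsilon$-neighborhoods of the blocks are disjoint, and each of them, truncated at $0$, lies in an interval of one common grid. For the first property, take every twelfth block of the sum. For the second, use two staggered grids of each type.

Fix a class and samples $x_j,x_j'$. In each grid interval put the last upward step at $l'$. For every block place a pulse of height $a$, either on $[x_j'-\varepsilon,x_j']$ or on $[x_j,x_j+\varepsilon]$, whichever has the larger integral of $Z$. Each choice is one bit. If $l>0$, take $p_0=l+n_I\varepsilon$, so that $b_I=0$. If $l=0$, take $p_0=0$ and truncate the pulses at $0$. Lemma~\ref{lower} applies, and Eq.~\eqref{psi} gives $\sum_In_I/\theta_I\lesssim(a/w)\int\psi\,d\gamma$.

Let $\gt_0$ be the deterministic profile with every pulse in its first position. Its only negative atoms are at the $x_j'$, and $\int\psi\,d\gt_0\ge0$ because $\psi$ decreases to zero. Hence
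\[
G_s(\gamma)+\frac s2\E\int(\gt-\gamma)Z\,dq\ge NP+LK-D-\int V\,d\gamma-a\sum_jV(x_j')+\frac{sa}2\sum_j\E\Pi_{j,\varepsilon}.
\]
Lemma~\ref{upper} gives $T_s\le NP+LK$. Average over the samples, use Eq.~\eqref{V}, and multiply by $w/a=O(L^{-2})$. This proves Eq.~\eqref{pulse}.

Finally, Eq.~\eqref{mono} gives $Z_x-Z_{x'}\le N\varepsilon+\Pi_{j,\varepsilon}/\varepsilon$ up to averages of $|\chi|$ over the two pulses. Symmetrizing and averaging over $x'$ yields
\[
U_j\le N\varepsilon+\bar\chi_\varepsilon+\bar\Pi_\varepsilon/\varepsilon,\qquad\bar\Pi_\varepsilon=\E_{x'}\big[\Pi_{j,\varepsilon}(x,x')+\Pi_{j,\varepsilon}(x',x)\big],
\]
where $\bar\chi_\varepsilon$ collects those averages. On each sample, choose $\varepsilon$ with $U_j/4<N\varepsilon\le U_j/2$. It follows that
\[
U_j^2=O\Big(N^{-12}+\sum_\varepsilon\big(\bar\chi_\varepsilon^2+N\bar\Pi_\varepsilon\big)\Big).
\]
There are $O(\log N)$ values of $\varepsilon$. Equations~\eqref{Xi}, \eqref{noise} and \eqref{pulse} therefore bound the last term of Eq.~\eqref{split} by $\lesssim\Omega$.
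\end{proof}

\begin{proof}[Proof of the Theorem]
We first bound $D(1)$. Put $\tau(q)=q-2\lambda\psi'(q)/N$, with $\lambda=\lambda(1)\le L^2$. This map fixes $0$ and $1$, and $\tau'=1+O(\lambda K^{-2})$. Use the time-changed martingale $\Phi_x(\tau,Y_\tau)$ as a scalar control, with Brownian motion $\int dB_\tau/\sqrt{\tau'}$. For every admissible $\gamma$,
\[
G_1(\gamma)\ge N\int\Lambda(\tau)\sqrt{\tau'}\,dq+\frac N2\int\gamma\,(\tau-q)\,dq .
\]
The last term is at least $\lambda\int\psi\,d\gamma$. In the first, use $\sqrt{\tau'}=\tau'-\frac12(\tau'-1)+O(\lambda^2K^{-4})$ and $\int\Lambda\,dq=P$, which is the equality case of the scalar control bound for $\gamma_*$. After integration by parts, the first term equals
\[
NP-\lambda\int\gamma_*(\tau)\tau'|\psi'|\,dq+O(\lambda^2K).
\]
The integral is $\lesssim K$ by the upper bound on $\gamma_*$. Thus $D(1)=O(KL^5)$.

The envelope theorem, Eq.~\eqref{guerra} and Lemma~\ref{fluct} give, for almost every $s$ with $D(s)\le N$,
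\[
-sD'(s)=\frac s{4N}\int\E\cE\,d\gamma-L\,1_{s>s_0}\int\psi\,d\gamma\lesssim\frac{D(s)}L+KL^2,
\]
once $L$ exceeds the hidden factors. Take $L$ larger than those factors times $\log N$. Gronwall's inequality then gives $D=O(KL^5)$ on all of $[N^{-2},1]$, so the condition $D\le N$ is never violated.

At $s=N^{-2}$ we have $\lambda=0$, and Eq.~\eqref{control} gives $G_s(\go)\le F(y)+O(1)$. Hence $F(y)\ge NP-O(KL^5)$. Since $\go(0)=2y$, Eq.~\eqref{guerra} with $2y$ in place of $y$ also gives $F(2y)\le G_1(\go)\le NP+LK$. For any convex function of a Gaussian vector with finite exponential moments, the scaled logarithmic moment $F$ is convex~\cite{WKC}. Therefore
\[
F(0)\ge2F(y)-F(2y)\ge NP-O(KL^5).
\]
The inequality $F(0)\le NP$ is Guerra's bound. Finally, the bound on $F(2y)$ and Markov's inequality give $\E(\max\cH-NP)_+\le LK+1/y$. Together with the bound on the mean, this yields $\E|\max\cH-NP|=O(KL^5)$. Divide by $N$.
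\end{proof}

In conclusion, if Eq.~\eqref{FSC} holds for Gaussian SK with $A\ne0$, then $\omega\ge4/5$. The baseline also applies to single instances. For any heuristic, the excess of its energy density over $e_\infty$ equals its true error on that instance, up to a term of mean size $N^{-4/5}(\log N)^C$, with no exact solver or reference data needed. In particular, for fixed $A>0$, the probability that a ground state lies at or above $e_\infty+AN^{-2/3}$ is at most $A^{-1}N^{-2/15}(\log N)^C$. These statements are asymptotic. They do not question the data for $N\le1023$ in Ref.~\cite{B23}, where $2/3$ may serve as an effective exponent, and they do not concern its lattice results. We have not proved a matching lower bound; together with Ref.~\cite{AL}, the theorem gives $4/5\le\omega\le11/12$.

\subsection*{Competing Interests}
None.

\end{document}
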